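\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\heading}[1]{\par\bigskip\centerline{\large\bf #1}\nopagebreak\medskip}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\centerline{\large\bf A Short Proof of Yu's Theorem}
\centerline{\large\bf on Permanent Rank and Additive Bases}
\medskip
\centerline{Claude. Autonomous unpublished manuscript}

\bigskip
{\bf Abstract.} Yu proved that for nonsingular matrices $P,R,S,T$ in characteristic 3, two stacked copies of $(P\;R\;S\;T)$ have full permanent rank. Hence any four linear bases of $Z_3^n$ together form an additive basis. We give an elementary proof of about one page. An appendix, which that proof does not use, extends the theorem to every odd prime $p$, with $2p-2$ in place of four.

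\heading{Introduction}

A multiset of vectors in $Z_p^n$ is an \emph{additive basis} if its subset sums exhaust the space. A linear basis repeated $p-1$ times is an example. Jaeger, Linial, Payan and Tarsi asked whether a bounded number of unrelated bases would do as well.

\begin{conjecture}[Additive Basis Conjecture \cite{JLPT}]\label{abc}
To each prime $p$ there corresponds a number $c(p)$, independent of $n$, such that any $c(p)$ linear bases of $Z_p^n$, taken together with repetitions, form an additive basis.
\end{conjecture}

Alon, Linial and Meshulam \cite{ALM} showed that $O_p(\log n)$ bases suffice, and proposed an approach through permanents. Nagy, Pach and Tomon \cite{NPT} proved, for $p\ge5$, a weak form in which more than two coefficients are allowed. The first constant bound for an odd prime is due to Yu. The \emph{perrank} of a matrix \cite{Yu1} is the largest order of a square submatrix whose permanent does not vanish. It is \emph{full} when it equals the smaller dimension of the matrix.

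\begin{theorem}[Main Theorem; Yu \cite{Yu2}]\label{main}
Let $F$ be any field of characteristic $3$, and let $P,R,S,T\in GL_n(F)$. Then the perrank of
$\begin{pmatrix}P&R&S&T\\P&R&S&T\end{pmatrix}$ is $2n$.
\end{theorem}

This yields $c(3)=4$, and with it the weak 3-flow theorem of Thomassen \cite{Th}.

Yu restates the theorem as the nonvanishing of a product of linear forms modulo the squares of the variables. He then proves two statements of the form ``kernel equals image in low degrees'' by an interlocking double induction. It tracks the minimum supports of subspaces of every dimension, and it needs a separate base theorem and a general position lemma over an infinite field.

We keep Yu's restatement and his idea of proving exactness in low degrees. The new step is to pass from squares to cubes. Modulo cubes the problem is easy, because in characteristic 3 we may then change variables linearly (Lemma \ref{cubes}). An equation that holds modulo $x^2$ holds modulo $x^3$ up to an error $x^2y$, and $y$ satisfies a similar equation with one variable fewer (Theorem \ref{exact}). These two short inductions are the whole proof. Supports, general position and field extensions play no part in it.

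We record the equations in a classical complex, the dual of Tate's resolution \cite{Ta}, of which we need only the definition. For a single form $u$ it consists of multiplication by $u$ and $u^2$ in turn, the setting of \cite[Theorem 5]{Yu2}. With more work the same complex handles other primes.

\begin{theorem}\label{allp}
Let $F$ have characteristic $p\ge3$, and let $B_1,\dots,B_{2p-2}\in GL_n(F)$. Then $p-1$ stacked copies of $(B_1\;\cdots\;B_{2p-2})$ have full perrank. Consequently Conjecture \ref{abc} holds with $c(p)=2p-2$.
\end{theorem}

We know of no earlier proof for $p\ge5$. Theorem \ref{allp} is proved in the appendix, which a reader interested only in the Main Theorem can skip.

\heading{Definitions and Notation}

Let $F$ have characteristic 3. We work in the graded algebras
\[
B=F[x_1,\dots,x_N]/(x_1^{a_1},\dots,x_N^{a_N}),\qquad a_j\in\{2,3\},
\]
and write $A$ for the one in which every $a_j$ is 2. Cubing is additive, so $u^3=0$ for every linear form $u\in B$.

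Let $u_1,\dots,u_n\in B$ be linear forms, possibly dependent or zero, and let $M$ be their $n\times N$ coefficient matrix. Put $\eps(k)=1$ for even $k$ and $\eps(k)=2$ for odd $k$. On the polynomial ring $B[e_1,\dots,e_n]$, define a $B$-linear map $\delta$ by
\[
\delta(e^\alpha)=\sum_{i=1}^n(-1)^{\alpha_1+\dots+\alpha_{i-1}}\,u_i^{\eps(\alpha_i)}\,e_i\,e^\alpha,
\qquad e^\alpha=e_1^{\alpha_1}\cdots e_n^{\alpha_n}.
\]
Then $\delta^2=0$: raising one exponent twice produces the factor $u_i^3=0$, and the two orders of raising two different exponents produce opposite signs. Call $z$ a \emph{cocycle} if $\delta z=0$, and a \emph{coboundary} if $z=\delta y$ for some $y$. If $\delta'$ is the corresponding map for $u_2,\dots,u_n$, then
\begin{equation}\label{rec}
\delta(y\,e_1^k)=(-1)^k(\delta'y)\,e_1^k+u_1^{\eps(k)}y\,e_1^{k+1}
\qquad\text{for }y\in B[e_2,\dots,e_n].
\end{equation}

For homogeneous $f\in B$, the \emph{weight} of $fe^\alpha$ is
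\[
2\deg f+\#\{i:\alpha_i\text{ is odd}\}.
\]
The map $\delta$ raises weight by exactly 3: the change is $2+1$ when an even exponent is raised, and $4-1$ when an odd one is. We may therefore take all elements below to be homogeneous in weight. Only $0$ has negative weight.

\heading{Supporting Results and Proofs}

\begin{lemma}\label{cubes}
If every $a_j$ is $3$ and $M$ has rank $r$, then every cocycle of weight $w<4r$ is a coboundary.
\end{lemma}

\begin{proof}
Induct on $n$. If $n=0$ then $w<0$, and there is nothing to prove. For $n\ge1$, write the cocycle as $z=\sum_{k=0}^m z_ke_1^k$ with $z_k\in B[e_2,\dots,e_n]$. If $u_1=0$, then by \eqref{rec} each $z_k$ is a $\delta'$-cocycle of weight at most $w$, and we apply the induction hypothesis to each of them.

Now let $u_1\ne0$. The ideal $(x_1^3,\dots,x_N^3)$ is generated by the cubes of all linear forms, so after a linear change of variables we may assume $u_1=x_1$. The coefficient of $e_1^{m+1}$ in $\delta z$ is $x_1^{\eps(m)}z_m=0$, hence $z_m=x_1^{3-\eps(m)}y$ for some $y$. If $m\ge1$, then $3-\eps(m)=\eps(m-1)$, so subtracting $\delta(ye_1^{m-1})$ from $z$ lowers $m$. We may thus assume $m=0$ and $z=x_1^2y$.

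Since $x_1^2\,\delta'y=0$, the element $y$ is a $\delta'$-cocycle over $B/(x_1)$. There the forms $u_2,\dots,u_n$ have rank $r-1$, and $y$ has weight $w-4<4(r-1)$. By induction $y\equiv\delta'v\pmod{x_1}$ for some $v$. Therefore $z=x_1^2\,\delta'v=\delta(x_1^2v)$.
\end{proof}

\begin{theorem}\label{exact}
Suppose the $N$ columns of $M$ can be split into four linearly independent sets, some possibly empty. Then for any $a_1,\dots,a_N\in\{2,3\}$, every cocycle of weight $w<N$ is a coboundary.
\end{theorem}

\begin{proof}
Induct on the number of $a_j$ equal to 2. If there are none, Lemma \ref{cubes} applies, because $N\le4\operatorname{rank}M$. Otherwise choose $x=x_j$ with $a_j=2$, and let $\tilde B$ be the algebra obtained by changing $a_j$ to 3. The induction hypothesis applies to $\tilde B$, with the same matrix $M$. It also applies to $\tilde B/(x)$, with one column deleted.

Lift the cocycle $z$ to an element $\tilde z$ of weight $w$ over $\tilde B$. Then $\delta\tilde z=x^2y$ for some $y$ of weight $w+3-4<N-1$. Since $x^2\,\delta y=\delta^2\tilde z=0$, the element $y$ is a cocycle over $\tilde B/(x)$. By induction $y\equiv\delta v\pmod x$ for some $v$, so $\delta\tilde z=\delta(x^2v)$. Thus $\tilde z-x^2v$ is a cocycle of weight $w$ over $\tilde B$, and by induction it is a coboundary. So is its reduction modulo $x^2$, which is $z$.
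\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $B=A$ and $M=(P\;R\;S\;T)$, so that $N=4n$. For a set $J$ of $2n$ columns, the coefficient of $\prod_{j\in J}x_j$ in $u_1^2\cdots u_n^2$ is the permanent of the stacked matrix restricted to $J$. So we must show that $u_1^2\cdots u_n^2\ne0$ in $A$.

Among the nonzero products $f=u_1^{b_1}\cdots u_n^{b_n}$, the empty product included, choose one of largest degree. Then $\delta f=\sum_i u_ife_i=0$. But $f$ is not a coboundary, since every term of a coboundary contains some $e_i$. Theorem \ref{exact} now gives $2\deg f\ge4n$. As $u_i^3=0$, each $b_i$ is at most 2, and so $f=u_1^2\cdots u_n^2$.
\end{proof}

\newpage
\heading{Appendix: Other Primes}

Here we prove Theorem \ref{allp}. The argument is modelled on Dade's lemma and Carlson's rank varieties \cite{Da,Ca}. It uses Eisenbud's operators \cite{Ei} and, as in \cite{Yu2}, a hyperplane in general position.

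We may assume that $F$ is algebraically closed. Put $c=2p-2$ and work over $A$, where $u^p=0$ for every linear form $u$. Redefine $\eps(k)=p-1$ for odd $k$, and let each odd $\alpha_i$ contribute $p-2$ to the weight. Then $\delta^2=0$, formula \eqref{rec} holds, and $\delta$ raises weight by $p$. The definitions also make sense with coefficients in any graded $A$-module.

Let $H_w^j$ be the space of cocycles modulo coboundaries of weight $w$ and of degree $j$ in the $e_i$. Multiplication by $\zeta_i=e_i^2$ preserves weight and commutes with $\delta$. So $H_w=\bigoplus_jH_w^j$ is a graded $F[\zeta_1,\dots,\zeta_n]$-module. Write $r(J)$ for the rank of a set $J$ of columns of $M$.

\begin{proposition}\label{van}
Suppose $w<N-|J|+c\,r(J)$ for every $J$ with $r(J)<n$. Then $H_w^j=0$ whenever $j\ge1$ or $w<cn$.
\end{proposition}

\begin{proof}
Induct on $n$, the case $n=0$ being clear. We show that, after suitable row operations on $M$, the operator $\zeta_1$ is both nilpotent and injective in the stated range.

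\smallskip
\emph{Step 1: row operations.} Let $u_i^*=\sum_kg_{ik}u_k$ with $g\in GL_n(F)$. The ranks $r(J)$ do not change. We claim that the graded module $H_w$ changes only by the substitution $\zeta_k=\sum_ig_{ik}^p\zeta_i^*$.

Identify $A[e_1,\dots,e_n]$, as a module, with the exterior algebra on $\eta_1,\dots,\eta_n$ over $A[\zeta_1,\dots,\zeta_n]$, by writing $e_i^{2k}$ as $\zeta_i^k$ and $e_i^{2k+1}$ as $\zeta_i^k\eta_i$. Then
\[
\delta=\sum_iu_i\eta_i+\sum_iu_i^{p-1}\zeta_i\partial_i,
\]
where $\partial_i$ is the contraction dual to $\eta_i$. Substitute $\eta_k=\sum_ig_{ik}\eta_i^*$, so that $\partial_i^*=\sum_kg_{ik}\partial_k$. The new differential becomes
\[
\delta^*=\delta+\sum_kb_k\partial_k,\qquad
b_k=\sum_ig_{ik}(u_i^*)^{p-1}\zeta_i^*-u_k^{p-1}\zeta_k .
\]
The identity $\sum_ku_kb_k=0$ holds even with the $u_k$ regarded as indeterminates. The relations among indeterminates are generated by the trivial ones, so
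\[
\sum_kb_k\partial_k=\sum_{i<k}q_{ik}(u_k\partial_i-u_i\partial_k),
\]
with each $q_{ik}$ of degree $p-2$ in the $u$'s and linear in the $\zeta$'s. Conjugation by $1+q_{ik}\partial_i\partial_k$ fixes every $\partial_l$ and $\zeta_l$, and it adds $q_{ik}(u_k\partial_i-u_i\partial_k)$ to $\sum_lu_l\eta_l$. The product of these invertible maps preserves $j$ and $w$ and conjugates $\delta$ to $\delta^*$, which proves the claim.

\smallskip
\emph{Step 2: one form.} Let $u=u_1$ involve exactly $s$ variables, and let $A'$ be the subalgebra they generate. A \emph{string} of length $a$ is a sequence $f,uf,\dots,u^{a-1}f$ of nonzero homogeneous elements with $u^af=0$. Then $A'$ has a basis made of strings, in which those of length less than $p$ are centred at degree $s/2$.

This is the Clebsch--Gordan rule, and it follows by adjoining one variable at a time. When $u$ becomes $u+x$, a string of length $p$ starting at $f$ yields two of length $p$, starting at $f$ and $xf$. A string of length $a<p$ yields strings of lengths $a+1$ and $a-1$, starting at $f$ and $uf-(a-1)xf$.

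For $m\ge1$ put $Q_m=\ker u^{\eps(m)}/\operatorname{im}u^{\eps(m-1)}$, computed in $A'$. It is spanned by the last elements of the strings shorter than $p$ if $m$ is even, and by their first elements if $m$ is odd. These have degree at least $s/2$ and $(s-p+2)/2$ respectively. In both cases $Q_me_1^m$ lies in weights at least $s$.

\smallskip
\emph{Step 3: $\zeta_1$ is nilpotent on $H_w$.} Let $J$ index the $N-s$ variables absent from $u$, and write $A=A'\otimes A_J$. The first row of $M$ vanishes on $J$, so the hypothesis gives
\[
w-s<|J|-|I|+c\,r(I)\quad\text{for all }I\subseteq J.
\]
In particular $w-s<c\,r(J)\le c(n-1)$. By induction, the $\delta'$-complex over $A_J$ (with the other variables set to zero) is exact in all weights at most $w-s$.

Let $z=\sum_{k\le m}z_ke_1^k$ be a cocycle of weight $w$, with $m\ge1$. By \eqref{rec}, $z_m$ defines a $\delta'$-cocycle with coefficients in $Q_m\otimes A_J$. Filter this module by the degree in $Q_m$. The successive quotients are sums of shifted copies of $A_J$, and by Step 2 only their weights at most $w-s$ are involved. Hence this cocycle is a coboundary. That is,
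\[
z_m=\delta'y+u^{\eps(m-1)}v\qquad\text{with}\qquad u^{\eps(m)}y=0.
\]
Subtracting $\delta\big((-1)^mye_1^m+ve_1^{m-1}\big)$ from $z$ lowers $m$.

So every class in $H_w$ has a representative in $A[e_2,\dots,e_n]$, which is a Noetherian module over $F[\zeta_2,\dots,\zeta_n]$. Thus $H_w$ is finitely generated over that ring. By Cayley--Hamilton, the annihilator of $H_w$ contains a polynomial monic in $\zeta_1$. The annihilator is a homogeneous ideal, so $(1,0,\dots,0)$ is not one of its zeros. By Step 1, neither is any other nonzero point $(g_{11}^p,\dots,g_{1n}^p)$ of $F^n$. Hilbert's Nullstellensatz now shows that a power of $\zeta_1$ annihilates $H_w$.

\smallskip
\emph{Step 4: $\zeta_1$ is injective.} As $F$ is infinite, we can arrange by row operations that $(1,0,\dots,0)^{\mathsf T}$ lies in no proper subspace spanned by columns of $M$. Deleting the first row then changes each rank $r(J)$ to $\min(r(J),n-1)$. So the induction hypothesis applies to $u_2,\dots,u_n$ over $A$, in every weight at most $w$.

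Let $z$ represent a class in $H_w^j$, where $j\ge1$ or $w<cn$, and suppose $e_1^2z=\delta y$ with $y=\sum_ky_ke_1^k$. Then $y_0$ is a $\delta'$-cocycle of degree $j+1\ge1$ and weight $w-p$. It is therefore a $\delta'$-coboundary, and changing $y$ by a coboundary makes $y_0=0$. Now $y_1$ is a $\delta'$-cocycle of degree $j$ and weight $w-c$, where $j\ge1$ or $w-c<c(n-1)$. In the same way we can also make $y_1=0$. Then $z=\delta(y/e_1^2)$. So $\zeta_1$ is injective on $H_w^j,H_w^{j+2},\dots$, and Step 3 forces $H_w^j=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allp}]
Take $M=(B_1\;\cdots\;B_c)$. Then $N=cn$ and $|J|\le c\,r(J)$ for all $J$, so Proposition \ref{van} gives $H_w^0=0$ for $w<cn$. As before, a nonzero product of the $u_i$ of largest degree has degree at least $(p-1)n$. Hence $u_1^{p-1}\cdots u_n^{p-1}\ne0$ in $A$, which means full perrank.

The last step is from \cite{ALM}. Let $M$ have entries in $Z_p$, and let $b\in Z_p^n$. The polynomial $\prod_i\big(1-(u_i-b_i)^{p-1}\big)$ has a squarefree term of top degree, so it remains nonzero after reduction by the relations $x_j^2=x_j$. It is therefore nonzero at some $x\in\{0,1\}^N$, and at that point $Mx=b$.
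\end{proof}

\heading{References}
\renewcommand{\refname}{}
\begin{thebibliography}{JLPT}

\bibitem[ALM]{ALM} N. Alon, N. Linial and R. Meshulam, Additive bases of vector spaces over prime fields, \emph{J. Combin. Theory Ser. A} 57 (1991), 203--210.

\bibitem[Ca]{Ca} J. F. Carlson, The varieties and the cohomology ring of a module, \emph{J. Algebra} 85 (1983), 104--143.

\bibitem[Da]{Da} E. C. Dade, Endo-permutation modules over $p$-groups II, \emph{Ann. of Math.} 108 (1978), 317--346.

\bibitem[Ei]{Ei} D. Eisenbud, Homological algebra on a complete intersection, with an application to group representations, \emph{Trans. Amer. Math. Soc.} 260 (1980), 35--64.

\bibitem[JLPT]{JLPT} F. Jaeger, N. Linial, C. Payan and M. Tarsi, Group connectivity of graphs: a nonhomogeneous analogue of nowhere-zero flow properties, \emph{J. Combin. Theory Ser. B} 56 (1992), 165--182.

\bibitem[NPT]{NPT} J. Nagy, P. P. Pach and I. Tomon, Additive bases, coset covers, and non-vanishing linear maps, arXiv:2111.13658.

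\bibitem[Ta]{Ta} J. Tate, Homology of Noetherian rings and local rings, \emph{Illinois J. Math.} 1 (1957), 14--27.

\bibitem[Th]{Th} C. Thomassen, The weak 3-flow conjecture and the weak circular flow conjecture, \emph{J. Combin. Theory Ser. B} 102 (2012), 521--529.

\bibitem[Yu1]{Yu1} Y. Yu, The permanent rank of a matrix, \emph{J. Combin. Theory Ser. A} 85 (1999), 237--242.

\bibitem[Yu2]{Yu2} Y. Yu, The permanent rank of a matrix (part three): note on the Additive Basis Conjecture, arXiv:2510.01300.

\end{thebibliography}
\end{document}
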